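\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\claim}[1]{\smallskip\noindent{\bf Claim: #1.}\ }
\newcommand{\fr}{\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Mean curvature flow in metric measure spaces\\ with Ricci curvature bounded below}
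\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the level set mean curvature flow is well posed in every $\CD(K,N)$ space with $N<\infty$. It exists, it is unique, it is the limit of the minimizing movements of the perimeter, and it is stable under measured Gromov--Hausdorff convergence.
\end{abstract}

\section{Introduction}

In a metric measure space $(X,\sfd,\mm)$, one can try to move a set $E$ by mean curvature for a short time $h$ by minimizing
\begin{equation}\label{eq:ATW}
F\mapsto\Per(F)+\frac1h\int_{F\Delta E}\sfd_{\partial E}\,d\mm ,
\end{equation}
as proposed in $\R^n$ by Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS}. Only the distance and the measure appear in this formula. In $\R^n$, in the absence of fattening, the iterates converge to the level set flow of Evans--Spruck \cite{ES} and Chen--Giga--Goto \cite{CGG}, see \cite{Cha}. The level set flow was extended to smooth manifolds by Ilmanen \cite{Il}, and to arbitrary normed spaces, which include the crystalline case, by Chambolle--Morini--Ponsiglione \cite{CMP}. These theories rest on smooth test functions or on translation invariance. Neither is available in the singular spaces that arise from lower bounds on the Ricci curvature.

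The purpose of this paper is to show that the curvature bound alone is enough. We work in an arbitrary $\CD(K,N)$ space in the sense of Lott--Villani and Sturm \cite{LV,St}, with $N<\infty$. The space may be noncompact, collapsed, non-Hilbertian and branching. Adapting the formulations of Soner \cite{So} and of \cite{CMP}, we call a family of closed sets $E_t$ a \emph{superflow} if it grows at a controlled speed and $\sfd_t:=\sfd_{E_t}$ satisfies, in a weak sense,
\[
\partial_t\sfd_t\geq\Delta\sfd_t+K\sfd_t\qquad\text{in }\{\sfd_t>0\}.
\]
In Theorem~\ref{thm:avoid} we prove that two superflows, one of which is bounded, satisfy
\[
\dist(E_t,F_t)\geq e^{Kt}\dist(E_0,F_0).
\]
Our main result is Theorem~\ref{thm:main}. For every continuous $u_0$ which is constant outside a bounded set, there is exactly one continuous $u:X\times[0,\infty)\to\R$ starting from $u_0$ whose sublevel and superlevel sets are all superflows. It satisfies
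\[
\Lip(u(\cdot,t))\leq e^{-Kt}\Lip(u_0),
\]
and the scheme \eqref{eq:ATW} converges to its sublevel sets, up to fattening, for every choice of the minimizers. In Theorem~\ref{thm:stab} we show that $u$ depends continuously on the space. In particular, the classical flows on a sequence of closed manifolds with uniform bounds on the dimension and the Ricci curvature converge to the intrinsic flow of the limit space, even under collapse. We know of no earlier well-posedness result for mean curvature flow in this setting, even for $\RCD$, Alexandrov or Ricci limit spaces.

The main difficulty is to pass from the minimality of a set to an inequality for its distance function. In $\RCD(K,N)$ spaces this was done for local perimeter minimizers by Mondino--Semola \cite{MS} and Gigli--Mondino--Semola \cite{GMS}, by propagating Laplacian bounds with the Hopf--Lax semigroup. Antonelli--Pasqualetto--Pozzetta--Semola \cite{APPS} treated isoperimetric sets in non-collapsed spaces, and asked what happens in $\CD(K,N)$ spaces. These proofs use the linearity of the heat flow. In Theorem~\ref{thm:lap} we obtain a dimension-free bound of this type, for variable mean curvature, directly from the convexity of the entropy.

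The starting point is the theorem of Ambrosio, Di Marino and Gigli \cite{ADG} that the perimeter is the relaxation of the Minkowski content. It allows us to replace the perimeter with a functional at positive scale, akin to the nonlocal perimeter of \cite{CMP12}. We choose this functional so that its Euler--Lagrange equation is an optimal transport plan for the quadratic cost. As a byproduct, sets with mean curvature bounded above have Minkowski content equal to their perimeter. In $\CD(K,N)$ spaces this gives an answer to the question that closes \cite{ADG}.

\section{Basic setting and preliminaries}

We always assume that $(X,\sfd)$ is complete and separable and has more than one point, and that $\mm$ is a Borel measure with full support, finite on bounded sets. We also assume that $(X,\sfd,\mm)$ satisfies $\CD(K,N)$ in the sense of \cite{St}, with $K\in\R$ and $1<N<\infty$.

As in \cite{ADG}, $\sfd_A$ is the distance from $A$, with $\sfd_\emptyset=\infty$, and $A^r:=\{\sfd_A<r\}$. The slope of $f$ is $\lip(f)$, and $T_rf(x):=\sup_{B_r(x)}f$. Thus
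\begin{equation}\label{eq:T}
\{T_rf>z\}=\{f>z\}^r,\qquad\limsup_{r\downarrow0}\frac{T_rf-f}{r}\leq\lip(f).
\end{equation}
For a probability measure $\mu$ we write $\Ent_\sigma(\mu):=\int\log\frac{d\mu}{d\sigma}\,d\mu$, with value $\infty$ if $\mu$ is not absolutely continuous with respect to $\sigma$. The curvature assumption is used only through the following known consequences.

\begin{itemize}
\item[(P1)] $X$ is proper and geodesic, and $\mm$ is locally doubling and vanishes on spheres. For every $M>0$ there is $c_M=c(K,N,M)>0$ with the following property. If $A\subset\overline B_M(x)$ is compact and $\lambda\in(0,1)$, the set of points $\gamma_{1-\lambda}$, where $\gamma:[0,1]\to X$ is a geodesic from $x$ to a point of $A$, has measure at least $(1-c_M\lambda)\mm(A)$. See \cite[Section 2]{St}. The last fact is the Brunn--Minkowski inequality between $A$ and a ball shrinking to $x$.
\item[(P2)] If $\mu_0,\mu_1$ have bounded support and finite entropy, there is a probability measure $\Pi$ on geodesics such that the law of $(\gamma_0,\gamma_1)$ is a $\sfd^2$-optimal coupling of $\mu_0,\mu_1$, and the law $\mu_\lambda$ of $\gamma_\lambda$ satisfies
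\[
\Ent_\mm(\mu_\lambda)\leq(1-\lambda)\Ent_\mm(\mu_0)+\lambda\Ent_\mm(\mu_1)-\frac K2\lambda(1-\lambda)\int\sfd^2(\gamma_0,\gamma_1)\,d\Pi .
\]
This is the limit of the $\CD(K,N')$ inequalities as $N'\to\infty$, see \cite[Proposition 1.6]{St}.
\item[(P3)] $X$ supports a local $(1,1)$-Poincar\'e inequality \cite{Ra}. Hence sets with equibounded perimeter are precompact in $L^1_{\rm loc}$ \cite{Mi}. By Cheeger's differentiation theorem \cite{Chee}, for every compact $U$ the space of Lipschitz functions is separable for the seminorm $\int_U\lip(f)\,d\mm$.
\end{itemize}
By (P1), $\lip(\sfd_A)=1$ on $\{0<\sfd_A<\infty\}$. For continuous $f$, the supremum defining $T_rf$ may be taken on the closed ball. For Lipschitz $g$, we have $\lip(g)=0$ a.e.\ on $\{g=0\}$.

If $E$ or $X\setminus E$ has finite measure, its perimeter is
\[
\Per(E):=\inf\Big\{\liminf_{n\to\infty}\int_X\lip(f_n)\,d\mm:\ f_n:X\to[0,1]\text{ Lipschitz},\ \int_X|f_n-\chi_E|\,d\mm\to0\Big\}.
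\]
It is invariant under complementation and lower semicontinuous for convergence in measure. Testing with $fg$ and $1-(1-f)(1-g)$ gives
\begin{equation}\label{eq:submod}
\Per(E\cap F)+\Per(E\cup F)\leq\Per(E)+\Per(F).
\end{equation}
If $f:X\to[0,1]$ is Lipschitz and $f$ or $1-f$ has bounded support, then
\begin{equation}\label{eq:coarea}
\int_0^1\Per(\{f>z\})\,dz\leq\int_X\lip(f)\,d\mm
\end{equation}
by \cite[Lemma 3.2 and Theorem 3.6]{ADG}. We need the relaxation theorem of \cite{ADG} in the following form, which has the same proof.

\begin{lemma}\label{lem:rec}
Assume that $\Per(E)<\infty$ and that $E$ or $X\setminus E$ is bounded. There are a ball $B$ and open sets $A_\rho$, $\rho>0$, which coincide with $E$ outside $B$ and satisfy
\[
\lim_{\rho\downarrow0}\mm(A_\rho\Delta E)=0,\qquad\limsup_{\rho\downarrow0}\frac{\mm((A_\rho)^\rho\setminus A_\rho)}\rho\leq\Per(E).
\]
\end{lemma}
\begin{proof}
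Multiplying $f_n$ or $1-f_n$ by a fixed cutoff function, we can assume that $f_n=\chi_E$ outside a fixed ball $B$. Given $\delta\in(0,1/2)$, choose such a function $f$ with $\int|f-\chi_E|\,d\mm\leq\delta^2$ and $\int\lip(f)\,d\mm\leq\Per(E)+\delta$. By \eqref{eq:T}, for all small $\rho$,
\[
\int_0^1\mm(\{f>z\}^\rho\setminus\{f>z\})\,dz=\int_X(T_\rho f-f)\,d\mm\leq\rho(\Per(E)+2\delta).
\]
For some $z\in(\delta,1-\delta)$ the integrand is at most $\rho(\Per(E)+2\delta)/(1-2\delta)$, and $\mm(\{f>z\}\Delta E)\leq\delta$. Take $A_\rho=\{f>z\}$ and let $\delta$ tend to $0$ slowly with $\rho$.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $\alpha,\beta$ be nonzero finite measures on Polish spaces $Y,Y'$, and let $c\geq0$ be bounded and continuous on $Y\times Y'$. Assume that $\int\psi\,d\beta\leq\int g\,d\alpha$ for all bounded Borel functions $g\geq0$ and $\psi$ with $\psi(y)-g(x)\leq c(x,y)$. Then there is a measure concentrated on $\{c=0\}$ with second marginal $\beta$ and first marginal at most $\alpha$.
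\end{lemma}
\begin{proof}
The choice $g=\psi=1$ gives $\beta(Y')\leq\alpha(Y)$. Add to $Y'$ an isolated point $*$ of mass $\alpha(Y)-\beta(Y')$, and set $c(\cdot,*)=0$. In the Kantorovich dual problem \cite[Theorem 5.10]{Vi} we can normalize $\psi(*)=0$, which forces $g\geq0$. So the optimal cost is zero, and it suffices to restrict an optimal plan to $Y\times Y'$.
\end{proof}

\section{Distance from sets with mean curvature bounded above}

Let $u$ be the distance from a nonempty set, and let $g\geq0$ be Lipschitz with compact support in $\{u>0\}$. The role of $\nabla g\cdot\nabla u$ will be played by $\lip(u+g)-\lip(u)$. We also use a version of this quantity at scale $\rho>0$, which has the advantage of being continuous under uniform convergence of $u$:
\[
Q_\rho(u,g):=\frac{(T_\rho(u+g)-u-\rho)^+-g}{\rho}=\max\Big\{\frac{T_\rho(u+g)-(u+g)}\rho-1,\,-\frac g\rho\Big\}.
\]
This function vanishes outside $(\supp g)^\rho$, and $-g/\rho\leq Q_\rho(u,g)\leq\Lip(g)$. Applying \eqref{eq:T} on $\{g>0\}$ and on $\{g=\lip(g)=0\}$, we get
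\begin{equation}\label{eq:Qlim}
\limsup_{\rho\downarrow0}Q_\rho(u,g)\leq\lip(u+g)-\lip(u)\qquad\text{$\mm$-a.e.\ in $X$.}
\end{equation}

\begin{definition}\label{def:H}
Let $H:X\to\R$ be Lipschitz. A set $E$ with $\mm(E)>0$ and $\Per(E)<\infty$ has \emph{mean curvature at most $H$} if
\begin{equation}\label{eq:sub}
\Per(E)\leq\Per(F)+\int_{E\setminus F}H\,d\mm\qquad\text{for all Borel $F\subset E$ with $E\setminus F$ bounded.}
\end{equation}
\end{definition}

\begin{theorem}\label{thm:lap}
Let $H$ be $L$-Lipschitz and let $E$ have mean curvature at most $H$. Assume either that $E$ is bounded, or that $X\setminus E$ is bounded and $H\to+\infty$ at infinity. Let $\tilde E$ be the support of $\chi_E\mm$, and let $u:=\sfd_{\tilde E}$. Then, for every $\rho>0$ and every Lipschitz $g\geq0$ with compact support in $\{u>\rho\}$,
\begin{equation}\label{eq:lap}
\int_XQ_\rho(u,g)\,d\mm\geq-\int_Xg\Big(H+(L-K)u+\frac{K\rho}2\Big)\,d\mm .
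\end{equation}
Moreover $\mm(\tilde E\Delta E)=0$ and $\lim_{t\downarrow0}\mm(\tilde E^t\setminus\tilde E)/t=\Per(E)$.
\end{theorem}

By \eqref{eq:Qlim}, inequality \eqref{eq:lap} is a form of $\Delta u\leq H+(L-K)u$. The rest of this section is devoted to its proof.

Put $P:=\Per(E)$, fix $x_0\in X$ and write $B_R$ for $B_R(x_0)$. Fix $\eta\in(0,1)$, and fix $R_0>1$ so large that $B_{R_0}$ contains the ball of Lemma~\ref{lem:rec} and, if $E$ is unbounded, $H\geq0$ outside $B_{R_0}$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to a small parameter $r\downarrow0$, with $\eta$ and $R_0$ fixed. With the notation of Lemma~\ref{lem:rec} we set
\[
a:=r^2,\quad A:=A_{r+2a},\quad R:=2R_0^2/r,\quad\Omega:=B_R,\quad D:=A\cap\Omega,\quad k:=e^{r(H+\eta)}.
\]
Let $w$ be the centered Gaussian density on $\R$ with variance $\eps^2$, and let $\theta(z):=\int_z^\infty w$. We choose $\eps\in(0,r)$ so small that
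\begin{equation}\label{eq:tau}
\tau:=\theta(a)+\sup_{|z|\geq a}\Big(1+\frac{2|z|}r\Big)w(z)\qquad\text{satisfies}\qquad\tau\,(1+\mm(\Omega))\big(1+\sup_\Omega k\big)\leq r^2.
\end{equation}
We use the costs $c_t(x,y):=(\sfd^2(x,y)-t^2)/(2t)$, $t>0$, which satisfy
\begin{equation}\label{eq:cost}
c_t(x,y)\geq\sfd(x,y)-t,\qquad c_{s+t}(x,y)\leq c_s(x,z)+c_t(z,y).
\end{equation}
For a bounded Borel function $\varphi:D\to[-a,\infty)$ we define
\[
\varphi_0:=\varphi,\qquad\varphi_t(y):=\inf_{x\in D}\varphi(x)+c_t(x,y),\qquad f_0:=\chi_D\,\theta(\varphi),\qquad f_t:=\theta(\varphi_t).
\]
Then $f_t$ is nondecreasing in $t\geq0$. For the right choice of $\varphi$, it will approximate the characteristic function of $\{u<t\}$. Finally we put $\delta_0:=\frac12\min\{1,\mm(E)\}$ and
\[
e(\varphi):=\int_\Omega(f_r-f_0)\,d\mm,\qquad\ell(\varphi):=\int_D(1-f_0)\,d\mm,\qquad\mathcal G(\varphi):=e(\varphi)+\int_D(k-1)(1-f_0)\,d\mm .
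\]

\begin{lemma}\label{lem:min}
For small $r$, the functional $\mathcal G$ has a Lipschitz minimizer $\varphi$ under the constraint $\ell\leq\delta_0$. It satisfies
\begin{equation}\label{eq:min}
\ell(\varphi)=o(1),\qquad\int_\Omega|f_0-\chi_E|\,d\mm=o(1),\qquad e(\varphi)\leq r(P+o(1)).
\end{equation}
Moreover, there is a Lipschitz function $\xi:X\to[0,1]$ with $\int|\xi-\chi_E|\,d\mm=o(1)$ such that, uniformly over Borel sets $Z$,
\begin{equation}\label{eq:xi}
\int_Z\lip(\xi)\,d\mm\leq\frac1r\int_{Z\cap\Omega}(f_r-f_0)\,d\mm+o(1).
\end{equation}
\end{lemma}
\begin{proof}
\claim{a minimizer exists}
The constant $-a$ is admissible. For small $r$ we have $\mm(D)\geq\frac32\delta_0$, so the constraint bounds $\inf\varphi$ from above. Along a minimizing sequence, the functions $\varphi_r$ are therefore equibounded and equi-Lipschitz on $\Omega$. Replace $\varphi$ with
\[
\max\Big\{-a,\ \sup_{y\in\Omega}\big(\varphi_r(y)-c_r(\cdot,y)\big)\Big\}\leq\varphi.
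\]
This leaves $\varphi_r$ unchanged on $\Omega$ and increases neither $\ell$ nor $\mathcal G$. The new sequence is equibounded and equi-Lipschitz, and the Arzel\`a--Ascoli theorem gives a minimizer $\varphi$. We write $e$ and $\ell$ for $e(\varphi)$ and $\ell(\varphi)$.

\claim{$e=O(r)$}
For the competitor $-a$ we have $f_r\leq\theta(a)$ outside $D^{r+2a}$, by \eqref{eq:cost}. Hence $\mathcal G(-a)\leq\mm(A^{r+2a}\setminus A)+2r^2\leq r(P+o(1))$. Since $k-1\geq r(H+\eta)$, we get
\begin{equation}\label{eq:upper}
\frac er+\int_DH(1-f_0)\,d\mm+\eta\ell\leq P+o(1).
\end{equation}
On $D$ the function $H$ is bounded below, uniformly in $r$, and $\ell\leq\delta_0$. So $e=O(r)$ and $\int_D|H|(1-f_0)\,d\mm=O(1)$.

\claim{\eqref{eq:xi} holds}
The set $A':=\{x\in D:\varphi(x)<a\}$ is open, and it is nonempty by the constraint. On $\hat A:=\{\sfd_{A'}\leq r-3a\}$ we have $\varphi_r\leq-a$, hence $f_r\geq1-\tau$. Outside $A'$ we have $f_0\leq\tau$. Therefore
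\begin{equation}\label{eq:layer}
\chi_{\hat A\setminus A'}\leq f_r-f_0+2\tau,\qquad|f_0-\chi_{A'}|\leq f_r-f_0+\tau .
\end{equation}
Let $\xi_0:=(1-\sfd_{A'}/(r-3a))^+$. If $E$ is bounded, put $\xi:=\xi_0$ and $\Sigma:=\emptyset$. Otherwise put
\[
\xi:=\max\big\{\xi_0,\ \min\{1,2(\sfd(x_0,\cdot)-R+1)\}\big\},\qquad\Sigma:=\Omega\setminus B_{R-1}\subset D.
\]
In the second case $\mm(\Sigma\setminus A')\leq2\int_\Sigma(1-f_0)\,d\mm=o(1)$, because $\inf_\Sigma H\to\infty$. In both cases
\[
\lip(\xi)\leq\frac{\chi_{\Omega\cap\hat A\setminus A'}}{r-3a}+2\chi_{\Sigma\setminus A'},
\]
and \eqref{eq:xi} follows from \eqref{eq:layer} and \eqref{eq:tau}. In addition, $\xi=1$ on $A'':=A'\cup(A\setminus\Omega)$, and $\mm(\{\xi>0\}\setminus A'')=o(1)$.

\claim{$\ell=o(1)$}
By \eqref{eq:coarea} and \eqref{eq:xi} there is $z\in(0,1)$ such that $F:=\{\xi>z\}$ has $\Per(F)\leq e/r+o(1)$. Since $\mm(F\setminus E)=o(1)$, lower semicontinuity gives $\Per(F\cup E)\geq P-o(1)$. So $\Per(F\cap E)\leq e/r+o(1)$ by \eqref{eq:submod}.

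On $B_{R_0}$ the function $H$ is bounded, and $\chi_{E\setminus F}-\chi_D(1-f_0)\to0$ in $L^1$ by \eqref{eq:layer}. Outside $B_{R_0}$ the sets $E$ and $A$ coincide, $H\geq0$ on them, and $\chi_{E\setminus F}\leq\chi_{D\setminus A'}\leq\chi_D(1-f_0)/(1-\tau)$. Thus \eqref{eq:sub}, applied to $F\cap E$, gives
\[
P\leq\frac er+\int_DH(1-f_0)\,d\mm+o(1).
\]
Comparing with \eqref{eq:upper} we obtain $\ell=o(1)$. The bound on $e$ in \eqref{eq:min} now follows from \eqref{eq:upper}. The convergence of $f_0$ and $\xi$ follows from $\mm(A\Delta E)=o(1)$ and \eqref{eq:layer}.
\end{proof}

From now on $\varphi$ is this minimizer. We introduce the measures $\sigma_0:=\chi_Dw(\varphi)\mm$ and $\sigma_t:=w(\varphi_t)\mm$, which play the role of surface measures on the level sets of $u$. For $0\leq s<t$ we set
\[
\Delta_{s,t}(x,y):=\varphi_s(x)+c_{t-s}(x,y)-\varphi_t(y),\qquad\Theta_{s,t}(y):=H(y)+\eta+Lt-K\,\frac{s+t}2,
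\]
where $x\in D$ if $s=0$. By \eqref{eq:cost}, $\Delta_{s,t}\geq0$ and $\Delta_{0,t}(x,y)\leq\Delta_{0,s}(x,z)+\Delta_{s,t}(z,y)$. The next lemma is the only place where (P2) is used.

\begin{lemma}\label{lem:hall}
Let $r<t\leq R_0$ and $0<s<t$. Let $S\subset B_{R_0}\cap\{\varphi_t\leq a\}$ be compact, and let $S':=\{x:\Delta_{s,t}(x,y)=0\text{ for some }y\in S\}$. Then, uniformly in $s$, $t$ and $S$,
\[
\int_Se^{-(t-s)\Theta_{s,t}}\,d\sigma_t\leq(1+o(1))\,\sigma_s(S').
\]
\end{lemma}
\begin{proof}
\claim{there is a measure $\pi_0$ on $D\times\Omega$, concentrated on $\{\Delta_{0,r}=0\}$, with second marginal $\chi_\Omega\sigma_r$ and first marginal at most $k\sigma_0$}
Let $g\geq0$ and $\psi$ be bounded Borel functions with $\psi(y)-g(x)\leq\Delta_{0,r}(x,y)$ on $D\times\Omega$. For small $\kappa>0$ the function $\varphi+\kappa g$ is admissible, because $\ell(\varphi)<\delta_0$. It satisfies $(\varphi+\kappa g)_r\geq\varphi_r+\kappa\psi$ on $\Omega$. By minimality,
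\[
0\leq\int_\Omega\big(\theta(\varphi_r+\kappa\psi)-\theta(\varphi_r)\big)\,d\mm-\int_Dk\big(\theta(\varphi+\kappa g)-\theta(\varphi)\big)\,d\mm .
\]
Dividing by $\kappa$ and letting $\kappa\downarrow0$ gives $\int_\Omega\psi\,d\sigma_r\leq\int gk\,d\sigma_0$. The claim follows from Lemma~\ref{lem:dual}.

\smallskip
We can assume $\mm(S)>0$. Put $Z:=\int_Se^{-(t-s)H}d\sigma_t$ and $\nu:=Z^{-1}\chi_Se^{-(t-s)H}\sigma_t$. For $\delta>0$, let $\mathcal A$ be the set of probability measures $\mu$ on $D$ with finite entropy which have a coupling with $\nu$ satisfying $\int\Delta_{0,t}\leq\delta$. The same bound then holds for every $\sfd^2$-optimal coupling.

The set $\mathcal A$ is not empty. Indeed, by continuity and compactness, $S$ splits into finitely many Borel sets $S_i$ such that $\Delta_{0,t}<\delta$ on $U_i\times S_i$ for some ball $U_i\subset D$. Hence
\[
G:=\inf_{\mu\in\mathcal A}\Ent_{\sigma_0}(\mu)
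\]
is finite. In the rest of the proof, $C$ denotes constants independent of $\delta$ and $\mu$, and $K_\eps:=K-K^2\eps^2$.

\claim{for $\mu\in\mathcal A$ and $\lambda\in(0,1)$, the geodesic from $\mu$ to $\nu$ given by {\rm(P2)} satisfies}
\begin{equation}\label{eq:conv}
\Ent_{\sigma_{\lambda t}}(\mu_\lambda)\leq(1-\lambda)\Ent_{\sigma_0}(\mu)+\lambda\Ent_{\sigma_t}(\nu)-\frac{K_\eps}2\lambda(1-\lambda)t^2+C\delta .
\end{equation}
Let $\gamma$ be a geodesic from $D$ to $S$, and put $p:=\varphi(\gamma_0)$, $q:=\varphi_t(\gamma_1)$ and $\Delta:=\Delta_{0,t}(\gamma_0,\gamma_1)$. We have $c_{\lambda t}(\gamma_0,\gamma_\lambda)=\lambda c_t(\gamma_0,\gamma_1)$, and similarly on the second part of $\gamma$. Therefore
\begin{equation}\label{eq:add}
\Delta_{0,\lambda t}(\gamma_0,\gamma_\lambda)+\Delta_{\lambda t,t}(\gamma_\lambda,\gamma_1)=\Delta .
\end{equation}
It follows that $|\varphi_{\lambda t}(\gamma_\lambda)-(1-\lambda)p-\lambda q|\leq\Delta$. Also $\sfd^2(\gamma_0,\gamma_1)=t^2+2t(q-p+\Delta)$. All these quantities are bounded, and $V:=-\log w$ is quadratic with $V''=\eps^{-2}$. Hence
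\begin{multline*}
V(\varphi_{\lambda t}(\gamma_\lambda))-\frac K2\lambda(1-\lambda)\sfd^2(\gamma_0,\gamma_1)\\
\leq(1-\lambda)V(p)+\lambda V(q)-\lambda(1-\lambda)\Big(\frac{(q-p)^2}{2\eps^2}+Kt(q-p)+\frac{Kt^2}2\Big)+C\Delta .
\end{multline*}
The expression in the large parentheses is at least $K_\eps t^2/2$. Since $\Ent_{\sigma_{\lambda t}}(\mu_\lambda)=\Ent_\mm(\mu_\lambda)+\int V(\varphi_{\lambda t})\,d\mu_\lambda$, integrating against $\Pi$ and using (P2) gives \eqref{eq:conv}.

\claim{with $\bar H:=\int H\,d\nu+\eta+L(t+2a)$, one has}
\begin{equation}\label{eq:G}
G\leq\Ent_{\sigma_t}(\nu)+t\bar H-\frac{K_\eps}2t(t-r)+C\delta .
\end{equation}
Take $\mu\in\mathcal A$ and $\lambda=r/t$. Since $\lambda R\geq2R_0$, we have $\sfd(x_0,\gamma_\lambda)<R_0+(1-\lambda)(R+R_0)\leq R$. So $\mu_\lambda$ is concentrated on $\Omega$. Let $\mu'$ be the first marginal of the probability measure $\frac{d\mu_\lambda}{d\sigma_r}(y)\,\pi_0(dx,dy)$. By Jensen's inequality, $\Ent_{k\sigma_0}(\mu')\leq\Ent_{\sigma_r}(\mu_\lambda)$, that is,
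\[
\Ent_{\sigma_0}(\mu')\leq\Ent_{\sigma_r}(\mu_\lambda)+r\int(H+\eta)\,d\mu' .
\]
Glue this plan with the law of $(\gamma_\lambda,\gamma_1)$. By \eqref{eq:add} we obtain a coupling of $\mu'$ and $\nu$ with $\int\Delta_{0,t}\leq\delta$. Thus $\mu'\in\mathcal A$.

On $D\times S$ we have $\sfd\leq t+c_t\leq t+2a+\Delta_{0,t}$. As $H$ is $L$-Lipschitz, this gives $\int(H+\eta)\,d\mu'\leq\bar H+L\delta$. Using \eqref{eq:conv} and taking the infimum over $\mu$, we get
\[
G\leq(1-\lambda)G+\lambda\Ent_{\sigma_t}(\nu)+r\bar H-\frac{K_\eps}2r(t-r)+C\delta .
\]
Since $G$ is finite, \eqref{eq:G} follows.

\smallskip
To conclude, take $\mu\in\mathcal A$ with $\Ent_{\sigma_0}(\mu)\leq G+\delta$, and let $\lambda=s/t$. We have $\Ent_{\sigma_t}(\nu)+(t-s)\int H\,d\nu=-\log Z$, so \eqref{eq:conv} and \eqref{eq:G} give
\[
\Ent_{\sigma_s}(\mu_\lambda)\leq-\log Z+b+C\delta,\qquad b:=(t-s)\Big(\eta+L(t+2a)-K_\eps\frac{s+t-r}2\Big).
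\]
The function $\zeta:=\min_{y\in S}\Delta_{s,t}(\cdot,y)$ is nonnegative with zero set $S'$, and $\int\zeta\,d\mu_\lambda\leq\delta$ by \eqref{eq:add}. The measure $\mu_\lambda$ is concentrated on $B_{2R}$. For every $n$, Jensen's inequality gives
\[
-\log\int_{B_{2R}}e^{-n\zeta}\,d\sigma_s\leq\Ent_{\sigma_s}(\mu_\lambda)+n\delta.
\]
Letting $\delta\downarrow0$ and then $n\to\infty$, we obtain $Ze^{-b}\leq\sigma_s(S')$. This is the statement, because $a,\eps\to0$ with $r$.
\end{proof}

We now replace $\sigma_t$ with the rate of growth of $f_t$. For each $x$, the function $t\mapsto f_t(x)$ is nondecreasing and locally Lipschitz on $(0,\infty)$. We denote its lower left derivative by $\dot f_t(x)$.

\begin{lemma}\label{lem:rate}
Let $r<t\leq R_0$ and $0<s\leq t-r^{3/2}$. Let $\psi:X\to[0,1]$ be Borel and vanish outside $B_{R_0}$. Then, uniformly in $s$, $t$ and $\psi$,
\begin{equation}\label{eq:rate}
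\int_X\psi\,e^{-(t-s)\Theta_{s,t}}\dot f_t\,d\mm\leq(1+o(1))\int_X(T_{t-s+3a}\psi)\,\dot f_s\,d\mm+o(1).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:T} and the layer cake formula, it suffices to consider $\psi=\chi_Y$ with $Y\subset B_{R_0}$. Since $\varphi\geq-a$, the function
\[
t\mapsto t\varphi_t+\frac{t^2}2+at=\inf_{x\in D}\Big(t(\varphi(x)+a)+\frac{\sfd^2(x,\cdot)}2\Big)
\]
is nondecreasing. Hence $\dot f_t\leq(1+(\varphi_t+a)/t)\,w(\varphi_t)$. So $\dot f_t\leq(1+2r)w(\varphi_t)$ on $\{|\varphi_t|\leq a\}$, and $\dot f_t\leq\tau$ elsewhere. By \eqref{eq:tau}, inner regularity and Lemma~\ref{lem:hall}, it remains to bound $\sigma_s(S')$ by the right hand side of \eqref{eq:rate}, for compact $S\subset Y\cap\{|\varphi_t|\leq a\}$.

Let $x\in S'$, and choose $y\in S$ with $c_{t-s}(x,y)=\varphi_t(y)-\varphi_s(x)$. Since $\varphi_s\geq-a-s/2$, \eqref{eq:cost} gives $\sfd(x,y)\leq t+2a$. Thus $S'\subset\Omega$, and the points of $S'$ with $|\varphi_s|>a$ contribute at most $\tau\mm(\Omega)$.

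If $|\varphi_s(x)|\leq a$, then $|c_{t-s}(x,y)|\leq2a$, and so $x\in Y^{t-s+3a}$. For $0<s'<s$, the inequality $\Delta_{s',t}(x,y)\geq0$ reads
\[
\varphi_{s'}(x)-\varphi_s(x)\geq c_{t-s}(x,y)-c_{t-s'}(x,y).
\]
Since $\partial_tc_t=-1-c_t/t$, letting $s'\uparrow s$ gives
\[
\dot f_s(x)\geq\Big(1-\frac{2a}{t-s}\Big)w(\varphi_s(x))\geq(1-2\sqrt r)\,w(\varphi_s(x)).
\]
Integrating over these points completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lap}]
Note that $\mm(E\setminus\tilde E)=0$. By \eqref{eq:min}, $\int_\Omega|f_r-\chi_E|\,d\mm\to0$.

\claim{for every $\delta>0$, one has $\frac1r\int_{\Omega\cap\{u\geq\delta\}}(f_r-f_0)\,d\mm\to0$}
Let $\zeta:X\to[0,1]$ be Lipschitz, equal to $1$ on $\{u\leq\delta/2\}$ and to $0$ on $\{u\geq\delta\}$. Then $\zeta\xi\to\chi_E$ in $L^1$ and $\int\xi\lip(\zeta)\,d\mm\to0$. By the definition of perimeter, $P\leq\liminf\int_{\{u<\delta\}}\lip(\xi)\,d\mm$. The claim follows from \eqref{eq:xi} and the bound on $e$ in \eqref{eq:min}.

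\claim{$f_t\to\chi_{\{u<t\}}$ in $L^1(B_{R_0})$ for every $t\in(0,R_0)$}
Take $\psi=\chi_Y$ in \eqref{eq:rate} and average over $s\in(0,r-r^{3/2})$. If $C$ bounds $|\Theta_{s,t}|$ on $B_{R_0}$, we get
\begin{equation}\label{eq:avg}
\int_Y\dot f_t\,d\mm\leq(1+o(1))\,\frac{e^{Ct}}r\int_{Y^{t+3a}}(f_r-f_0)\,d\mm+o(1),\qquad r<t\leq R_0 .
\end{equation}
Fix $t$, take $Y=B_{R_0}\cap\{u>t+2\delta\}$, and integrate \eqref{eq:avg} in time from $r$ to $t$. By the previous claim, $\int_Yf_t\,d\mm\to0$.

Suppose next that $u(y)<t-\delta$. Then $E\cap B_{t-\delta}(y)$ has positive measure. By \eqref{eq:min}, for small $r$ this ball contains a point of $D$ where $\varphi\leq0$. So $\varphi_t(y)$ is bounded above by a negative constant, and $f_t(y)\to1$.

Finally, \eqref{eq:avg} with $Y=B_{R_0}$ gives
\begin{equation}\label{eq:vol}
\int_{B_{R_0}}(f_{t_2}-f_{t_1})\,d\mm\leq P\int_{t_1}^{t_2}e^{Ct}\,dt+o(1),\qquad r\leq t_1<t_2\leq R_0 .
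\end{equation}
On $\{u=t\}$ we have just seen that $f_{t+\delta}-f_{t-\delta}\to1$ in measure. So \eqref{eq:vol} shows that $B_{R_0}\cap\{u=t\}$ is negligible, and the claim follows.

\claim{the Minkowski content of $\tilde E$ is $P$}
We can choose $R_0$ so that $B_{R_0}$ contains $\{u<1\}\setminus E$. By \eqref{eq:vol} with $t_1=r$, we have $\mm(\{u<t\}\setminus E)\leq P\int_0^te^{Cs}\,ds$ for $t<1$. Hence $\mm(\tilde E\setminus E)=0$ and the upper Minkowski content is at most $P$. The lower content is at least $P$ by \cite[Theorem 3.6]{ADG}, whose proof of this inequality does not use that $\mm(E)$ is finite.

\claim{\eqref{eq:lap} holds}
Choose $t_2>t_1>\rho$ with $t_1<u<t_2$ on $\supp g$. Take $R_0>t_2$ such that $B_{R_0}$ contains $(\supp g)^{\rho+1}$. Apply \eqref{eq:rate} with $s=t-\rho$ to a fixed multiple of $\psi_t:=(u+g-t)^+\chi_{\supp g}$. Since $X$ is geodesic,
\[
T_{\rho+3a}\psi_t\leq\big((T_\rho(u+g)-t)^++O(a)\big)\chi_{B_{R_0}}.
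\]
Now integrate over $t\in(t_1,t_2)$. By the second claim, along a sequence $r\downarrow0$ and for a.e.\ $x\in B_{R_0}$, the distribution functions $t\mapsto f_t(x)$ converge on a dense subset of $(0,R_0)$ to that of the Dirac mass at $u(x)$. Dominated convergence gives
\[
\int_Xg\,e^{-\rho(H+\eta+(L-K)u+K\rho/2)}\,d\mm\leq\int_X(T_\rho(u+g)-u-\rho)^+\,d\mm .
\]
It remains to let $\eta\downarrow0$ and use $e^{-z}\geq1-z$.
\end{proof}

\section{Superflows and the avoidance principle}

\begin{definition}[Superflow]\label{def:super}
A family $(E_t)_{t\geq0}$ of closed sets, with $\sfd_t:=\sfd_{E_t}$, is a \emph{superflow} if the following conditions hold.
\begin{itemize}
\item[(a)] For every $M>0$ there is $C_M$ such that $t\mapsto\min\{\sfd_t(x),M\}^2+C_Mt$ is nondecreasing for all $x\in X$.
\item[(b)] Let $0\leq s<t$ with $E_t\neq\emptyset$. Let $g\geq0$ be Lipschitz with compact support, and assume that the infimum of $\sfd_\tau(x)$ over $x\in\supp g$ and $\tau\in[s,t]$ is positive. Then
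\begin{equation}\label{eq:super}
\int_Xg\,(\sfd_t-\sfd_s)\,d\mm+\int_s^t\!\!\int_X\big(\lip(\sfd_\tau+g)-\lip(\sfd_\tau)-Kg\,\sfd_\tau\big)\,d\mm\,d\tau\geq0 .
\end{equation}
\end{itemize}
A continuous function $u:X\times[0,\infty)\to\R$ is a \emph{level set solution} if $(\{u(\cdot,t)\leq\lambda\})_t$ and $(\{u(\cdot,t)\geq\lambda\})_t$ are superflows for every $\lambda\in\R$.
\end{definition}

Condition (a) says that $E_t$ does not enter a ball whose squared radius decreases at a suitable constant rate. It implies
\begin{equation}\label{eq:speed}
E_t\subset\big\{\sfd_s\leq\sqrt{C_1(t-s)}\big\}\qquad\text{if }0\leq t-s<1/C_1 .
\end{equation}
Iterating, we get $\sfd_s\leq\sfd_t+C(1+t-s)$ for all $s<t$. In particular an empty superflow stays empty, and a bounded one stays bounded on bounded time intervals.

\begin{remark}{\rm
In an $\RCD(K,N)$ space, scaling $g$ and using the convexity of the slope shows that $\lip(\sfd_\tau+g)-\lip(\sfd_\tau)$ can be replaced in \eqref{eq:super} by $\nabla g\cdot\nabla\sfd_\tau$. So (b) is the inequality $\partial_t\sfd_t\geq\Delta\sfd_t+K\sfd_t$ in the sense of distributions. Written as in \eqref{eq:super}, it also makes sense when the Laplacian is nonlinear or multivalued.\fr}
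\end{remark}

\begin{theorem}\label{thm:avoid}
Let $(E_t)$ and $(F_t)$ be superflows, with $E_0$ bounded. Then
\[
\dist(E_t,F_t)\geq e^{Kt}\dist(E_0,F_0)\qquad\forall t\geq0 .
\]
\end{theorem}
\begin{proof}
Put $p_t:=\sfd_{E_t}$, $q_t:=\sfd_{F_t}$ and $\varrho(t):=\dist(E_t,F_t)$, so that $p_t+q_t\geq\varrho(t)$. Fix $T>0$. We can assume that $\varrho(0)>0$ and that $E_T$ and $F_T$ are nonempty. Let
\[
c:=\tfrac12\varrho(0)e^{-|K|T},\qquad M:=\varrho(0)e^{|K|T}+1,
\]
and let $U$ be a compact set containing $(E_t)^M$ for all $t\leq T$. For small $\eps>0$ put $\delta:=\eps c^2/16$, and let $\omega$ solve
\[
\omega'=K\omega-8\eps-2|K|\delta,\qquad\omega(0)=\varrho(0).
\]
We take $\eps$ so small that $c\leq\omega\leq M-1$ on $[0,T]$, $\delta\leq c/4$ and $2\eps M\leq1$. It suffices to prove that $\varrho\geq\omega$ on $[0,T]$.

Let $t_0$ be the supremum of the times $t\leq T$ such that $\varrho\geq\omega$ on $[0,t]$. By \eqref{eq:speed}, $\varrho(t_0)\geq\omega(t_0)$. Assume by contradiction that $t_0<T$. Again by \eqref{eq:speed}, we have $\varrho\geq\omega-\delta$ on some interval $[t_0,t_1]$ with $t_0<t_1\leq T$. For $p,q\geq0$ define
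\[
v:=\big(\omega(t)-p-q-\eps(p-q)^2\big)^+,\qquad\Phi(p,q,t):=v^3,
\]
\[
G_1:=-\partial_p\Phi=3v^2(1+2\eps(p-q)),\qquad G_2:=-\partial_q\Phi=3v^2(1-2\eps(p-q)).
\]
The function $\Phi$ is of class $C^2$, and direct computation gives
\begin{equation}\label{eq:signs}
G_1,G_2\geq0,\qquad\partial_qG_1=\partial_pG_2\leq0,\qquad(\partial_p-\partial_q)(G_1-G_2)\leq24\eps v^2 .
\end{equation}
We evaluate these functions at $(p_t(x),q_t(x),t)$, for $t\in[t_0,t_1]$. Wherever $v>0$ we have $x\in U$ and
\begin{equation}\label{eq:supp}
\omega-\delta\leq p_t+q_t\leq\omega,\qquad\eps(p_t-q_t)^2<\delta,\qquad\text{hence}\qquad c/4\leq p_t,\,q_t\leq M-1 .
\end{equation}
So the quadratic term in $v$ keeps the support away from both sets. Put $y(t):=\int_X\Phi(p_t,q_t,t)\,d\mm$, and note that $y(t_0)=0$.

\claim{$y(t)-Ct$ is nonincreasing on $[t_0,t_1]$ for some $C$}
Let $s<t$ be close. At points where $v>0$ at time $t$, (a) and \eqref{eq:supp} give $p_s\leq p_t+C(t-s)$ and $q_s\leq q_t+C(t-s)$. Since $\Phi$ is Lipschitz and nonincreasing in $p$ and $q$, we get $\Phi(p_t,q_t,t)\leq\Phi(p_s,q_s,s)+C(t-s)\chi_U$.

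\claim{$y'\leq0$ a.e.\ in $(t_0,t_1)$}
For a.e.\ $t$, the function $y$ is differentiable at $t$ and, as $\sigma\downarrow0$,
\begin{gather*}
\sup_U|p_{t+\sigma}-p_t|\to0,\qquad\int_U\big|\min\{p_{t+\sigma},M\}^2-\min\{p_t,M\}^2\big|\,d\mm=O(\sigma),\\
\int_t^{t+\sigma}\!\!\int_U\lip(p_\tau-p_t)\,d\mm\,d\tau=o(\sigma),
\end{gather*}
and the same holds for $q$. The first two properties follow from the monotonicity in (a). The third follows from the separability in (P3) and Lebesgue's differentiation theorem. Fix such a $t$. By the first two properties and \eqref{eq:supp}, Taylor's formula gives
\begin{equation}\label{eq:taylor}
y(t+\sigma)-y(t)=\int_X\big(3\sigma v^2\omega'-G_1(p_{t+\sigma}-p_t)-G_2(q_{t+\sigma}-q_t)\big)\,d\mm+o(\sigma),
\end{equation}
where $v$, $G_1$ and $G_2$ are evaluated at time $t$.

Let $g:=\kappa G_1(p_t,q_t,t)$, with $\kappa>0$ so small that $1+\kappa\,\partial_pG_1\geq0$. By \eqref{eq:supp}, $g$ is an admissible test function for $(E_\tau)$ on $[t,t+\sigma]$ when $\sigma$ is small. On $\supp g$ we have $\lip(p_\tau)=1$. By the chain rule and \eqref{eq:signs},
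\[
\lip(p_\tau+g)\leq\lip(p_t+g)+\lip(p_\tau-p_t)\leq1+\kappa(\partial_p-\partial_q)G_1+\lip(p_\tau-p_t).
\]
Therefore \eqref{eq:super} gives
\[
-\int_XG_1(p_{t+\sigma}-p_t)\,d\mm\leq\sigma\int_X\big((\partial_p-\partial_q)G_1-Kp_tG_1\big)\,d\mm+o(\sigma).
\]
The symmetric inequality holds for $G_2$ and $q$. Inserting both in \eqref{eq:taylor} and using \eqref{eq:signs}, we obtain
\[
y'(t)\leq3\int_Xv^2\Big(\omega'+8\eps-K\big(p_t+q_t+2\eps(p_t-q_t)^2\big)\Big)\,d\mm .
\]
By \eqref{eq:supp}, the factor multiplying $K$ differs from $\omega$ by at most $2\delta$ wherever $v>0$. So $y'(t)\leq0$.

\smallskip
The two claims give $y=0$ on $[t_0,t_1]$. Since $\mm$ has full support, $v$ vanishes everywhere. At the midpoint of a shortest geodesic from $E_t$ to $F_t$ we have $p_t=q_t=\varrho(t)/2$. Hence $\varrho\geq\omega$ on $[t_0,t_1]$, which contradicts the definition of $t_0$.
\end{proof}

\section{Minimizing movements and the level set flow}

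In this section we prove existence. Let $E$ be a Borel set such that $E$ or $X\setminus E$ is bounded. If $E$ is $\emptyset$ or $X$, we leave it fixed. Otherwise we minimize \eqref{eq:ATW} among the Borel sets $F$ with $\mm(F\Delta E)<\infty$. Minimizers exist by (P3) and lower semicontinuity, because $\sfd_{\partial E}\to\infty$ at infinity.

We always modify a minimizer $F$ on a negligible set so that the closures of $F$ and $X\setminus F$ are the supports of $\chi_F\mm$ and $\chi_{X\setminus F}\mm$. The problem is symmetric under complementation.

\begin{lemma}\label{lem:step}
Let $F$ be a minimizer. With $C_M:=4c_M$, where $c_M$ is the constant in {\rm(P1)}, one has
\begin{equation}\label{eq:step}
\min\{\sfd_F,M\}^2\geq\min\{\sfd_E,M\}^2-C_Mh\qquad\forall M>0.
\end{equation}
Assume that $C_1h<1$ and $F\neq\emptyset$. If $g\geq0$ is Lipschitz with compact support in $\{\sfd_E>0\}\cap\{\sfd_F>\rho\}$, then
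\begin{equation}\label{eq:disc}
\int_Xg\,(\sfd_F-\sfd_E)\,d\mm+h\int_X\Big(Q_\rho(\sfd_F,g)-Kg\big(\sfd_F-\tfrac\rho2\big)\Big)\,d\mm\geq0 .
\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in X$ and $0<\sigma<R\leq M$, and let $f:X\to[0,1]$ be Lipschitz. Apply (P1), with $\lambda=\sigma/R$, to the sets $\{f\geq z\}\cap\overline B_R(x)$, and integrate in $z$. This gives
\[
\Big(1-\frac{c_M\sigma}R\Big)\int_{B_R(x)}f\,d\mm\leq\int_{B_{R-\sigma}(x)}T_\sigma f\,d\mm .
\]
By \eqref{eq:T} we deduce
\[
\limsup_{\sigma\downarrow0}\frac1\sigma\int_{B_R(x)\setminus B_{R-\sigma}(x)}f\,d\mm\leq\int_{B_R(x)}\Big(\lip(f)+\frac{c_M}Rf\Big)\,d\mm .
\]
Let $\zeta_\sigma:=\min\{1,(\sfd(x,\cdot)-R+\sigma)^+/\sigma\}$. Then
\[
\limsup_{\sigma\downarrow0}\int_X\lip(f\zeta_\sigma)\,d\mm\leq\int_X\lip(f)\,d\mm+\frac{c_M}R\int_{B_R(x)}f\,d\mm.
\]
Letting $f$ run through an optimal sequence for $\Per(F)$, we obtain
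\[
\Per(F\setminus B_R(x))\leq\Per(F)+\frac{c_M}R\,\mm(F\cap B_R(x)).
\]
Suppose that $\sfd_E(x)\geq R+c_Mh/R$. Then $\sfd_E/h>c_M/R$ on $B_R(x)$, and minimality forces $\mm(F\cap B_R(x))=0$. That is, $\sfd_F(x)\geq R$.

Let $b:=\min\{\sfd_E(x),M\}$. If $b^2\leq4c_Mh$, then \eqref{eq:step} is trivial at $x$. Otherwise take for $R$ the larger solution of $R+c_Mh/R=b$. It satisfies $R^2>c_Mh$, hence $R^2\geq b^2-3c_Mh$. This proves \eqref{eq:step}.

If $C_1h<1$, then \eqref{eq:step} and its analogue for the complements show that $F$ is bounded if $E$ is, and that $X\setminus F$ is bounded if $X\setminus E$ is. By minimality, $F$ has mean curvature at most
\[
H:=(\sfd_{X\setminus E}-\sfd_E)/h.
\]
This function is $1/h$-Lipschitz, because $X$ is geodesic, and it tends to $+\infty$ at infinity if $X\setminus E$ is bounded. On $\supp g$ it equals $-\sfd_E/h$. So \eqref{eq:disc} is \eqref{eq:lap} with $L=1/h$.
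\end{proof}

For $C_1h<1$ we can iterate the minimization, with arbitrary choices of the minimizers. We denote by $E^h_t$ the set obtained after $\lfloor t/h\rfloor$ steps, and call $(E^h_t)_{t\geq0}$ a \emph{discrete flow}. The complements also form a discrete flow.

We say that a family $(E_t)$ of closed sets is a \emph{regular superflow} if (a) holds with the constants $C_M$ of Lemma~\ref{lem:step}, and
\begin{equation}\label{eq:reg}
\int_Xg\,(\sfd_t-\sfd_s)\,d\mm+\int_s^t\!\!\int_X\Big(Q_\rho(\sfd_\tau,g)-Kg\big(\sfd_\tau-\tfrac\rho2\big)\Big)\,d\mm\,d\tau\geq0
\end{equation}
for all $s,t,g$ as in (b) and all $\rho>0$ smaller than the infimum in (b). By \eqref{eq:Qlim} and Fatou's lemma, regular superflows are superflows.

To prove existence and stability together, we allow the space to vary. Let $X_n$ and $X$ be closed subsets of a proper metric space $(Z,\sfd)$, with measures $\mm_n$ and $\mm$. Assume that they all satisfy our standing assumptions with the same $K$ and $N$. We write $X_n\to X$ if the sets converge in the sense of Kuratowski and $\mm_n\to\mm$ in duality with $C_c(Z)$. This is a realization of pointed measured Gromov--Hausdorff convergence. Recall that Kuratowski convergence in $Z$ is equivalent to locally uniform convergence of the distance functions, with values in $[0,\infty]$.

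\begin{lemma}\label{lem:comp}
Let $X_n\to X$. For each $n$, let $(E^n_t)$ be a regular superflow in $X_n$, or else a discrete flow in $X_n$ with step $h_n\to0$. Then, along a subsequence, $E^n_t$ converges in the sense of Kuratowski for every $t$, and the limits $E_t$ form a regular superflow in $X$.
\end{lemma}
\begin{proof}
Let $\sfd^n_t$ be the distance from $E^n_t$. Put $t_n:=h_n\lfloor t/h_n\rfloor$ in the discrete case, and $t_n:=t$ otherwise. By (a) or \eqref{eq:step},
\begin{equation}\label{eq:mono}
t\mapsto\min\{\sfd^n_t(x),M\}^2+C_Mt_n\quad\text{is nondecreasing for all }x\in X_n .
\end{equation}
For each $x$ in a countable dense subset of $X$, choose points $x_n\in X_n$ converging to $x$, and apply Helly's theorem to these functions with $M=1$. Since distance functions are $1$-Lipschitz, along a subsequence $\min\{\sfd^n_t,1\}$ converges on $X$ for every $t$. Every Kuratowski limit point of $E^n_t$ is the zero set $E_t$ of the limit function. So $E^n_t\to E_t$, and (a) passes to the limit.

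Let $s,t,g,\rho$ be as in \eqref{eq:reg}. Extend $g$ to a nonnegative Lipschitz function on $Z$, with support so close to the original one that the infimum in (b) is still larger than $\rho$. Use the convergence at the points of a fine partition of $[s,t]$, and \eqref{eq:mono} between them. For large $n$ this gives $\sfd^n_\tau>\rho$ on $X_n\cap\supp g$, for all $\tau\in[s,t]$. Since $E_t\neq\emptyset$, \eqref{eq:mono} also shows, as after \eqref{eq:speed}, that the functions $\sfd^n_\tau$, $\tau\leq t$, are locally equibounded.

Hence \eqref{eq:reg} holds for $E^n$. In the discrete case it holds up to an error $O(h_n)$, by summing \eqref{eq:disc}. As all the spaces are geodesic, $Q_\rho(\sfd^n_\tau,g)(x_n)$, computed in $X_n$, converges to $Q_\rho(\sfd_\tau,g)(x)$ whenever $X_n\ni x_n\to x$. These functions are equibounded and vanish outside a fixed compact set. So the space integrals converge for each $\tau$, and dominated convergence gives \eqref{eq:reg} for $(E_t)$.
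\end{proof}

\begin{theorem}\label{thm:main}
Let $u_0:X\to\R$ be continuous and constant outside a bounded set. There is a unique level set solution $u$ with $u(\cdot,0)=u_0$. It has the following properties.
\begin{itemize}
\item[(i)] Every superflow with $E_0\subset\{u_0\leq\lambda\}$ satisfies $E_t\subset\{u(\cdot,t)\leq\lambda\}$ for all $t$, and likewise for superlevel sets. In particular $u$ depends monotonically on $u_0$, and the evolution of $\{u_0\leq\lambda\}$ depends only on this set.
\item[(ii)] $\Lip(u(\cdot,t))\leq e^{-Kt}\Lip(u_0)$ for all $t\geq0$.
\item[(iii)] Let $\{u_0<\lambda\}\subset E\subset\{u_0\leq\lambda\}$, with $E$ or $X\setminus E$ bounded, and let $(E^h_t)$ be any discrete flows starting from $E$. Fix $t\geq0$. As $h\downarrow0$, each compact subset of $\{u(\cdot,t)<\lambda\}$ is eventually contained in $E^h_t$, and each compact subset of $\{u(\cdot,t)>\lambda\}$ is eventually disjoint from $E^h_t$. In particular,
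\[
\mm(\{u(\cdot,t)=\lambda\})=0\qquad\Longrightarrow\qquad\lim_{h\downarrow0}\mm\big(E^h_t\,\Delta\,\{u(\cdot,t)\leq\lambda\}\big)=0 .
\]
\end{itemize}
\end{theorem}

For all but countably many $\lambda$, the assumption in the last implication holds for a.e.\ $t$, by Fubini's theorem.

\begin{proof}
For $\lambda<\mu$, the closed sets $\{u_0\leq\lambda\}$ and $\{u_0\geq\mu\}$ are disjoint, and one of them is compact. So their distance $\delta(\lambda,\mu)$ is positive. Since $u_0$ is uniformly continuous, $\delta(\lambda,\mu)$ is bounded below by a positive function of $\mu-\lambda$.

\claim{every level set solution satisfies {\rm(i)} and {\rm(ii)}, and there is at most one}
By Theorem~\ref{thm:avoid}, a superflow with $E_0\subset\{u_0\leq\lambda\}$ stays disjoint from $\{u(\cdot,t)\geq\mu\}$ for every $\mu>\lambda$. The case of superlevel sets is symmetric. This proves (i). Applying (i) to the sublevel sets of a second solution gives monotonicity and uniqueness. Theorem~\ref{thm:avoid} also gives
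\[
\dist\big(\{u(\cdot,t)\leq\lambda\},\{u(\cdot,t)\geq\mu\}\big)\geq e^{Kt}\delta(\lambda,\mu)\geq e^{Kt}\frac{\mu-\lambda}{\Lip(u_0)},
\]
which is (ii).

\claim{a level set solution exists}
For each rational $\lambda$, choose discrete flows starting from $\{u_0\leq\lambda\}$. Apply Lemma~\ref{lem:comp}, with $X_n=X$, to these flows and to their complements. We obtain regular superflows $(E^\lambda_t)$ and $(F^\lambda_t)$ with
\[
E^\lambda_t\cup F^\lambda_t=X,\qquad E^\lambda_0=\{u_0\leq\lambda\},\qquad F^\lambda_0\subset\{u_0\geq\lambda\}.
\]
By Theorem~\ref{thm:avoid},
\begin{equation}\label{eq:sep}
\dist(E^\lambda_t,F^\mu_t)\geq e^{Kt}\delta(\lambda,\mu)>0\qquad\text{for }\lambda<\mu .
\end{equation}
Define $u(x,t):=\inf\{\lambda\in\mathbb Q:x\in E^\lambda_t\}$. This function takes values between $\min u_0$ and $\max u_0$, and $u(\cdot,0)=u_0$. From \eqref{eq:sep} and $E^\lambda_t\cup F^\lambda_t=X$ we get
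\[
\{u(\cdot,t)<\lambda\}\subset E^\lambda_t\subset\{u(\cdot,t)\leq\lambda\},\qquad\{u(\cdot,t)>\lambda\}\subset F^\lambda_t\subset\{u(\cdot,t)\geq\lambda\}.
\]
By \eqref{eq:sep}, the functions $u(\cdot,t)$ have a common modulus of continuity for $t$ in bounded intervals. Applying \eqref{eq:speed} to $E^\lambda$ and $F^\lambda$ then shows that $u$ is continuous in time as well.

For any real $\lambda$, the set $\{u(\cdot,t)\leq\lambda\}$ is the decreasing intersection of the closed sets $E^\mu_t$ as $\mu\downarrow\lambda$ through rationals. Hence it is their Kuratowski limit. By Lemma~\ref{lem:comp}, the sublevel sets form a regular superflow. The same argument applies to the superlevel sets.

\claim{{\rm(iii)} holds}
By Lemma~\ref{lem:comp}, every sequence $h\downarrow0$ has a subsequence along which $E^h_t$ and $X\setminus E^h_t$ converge to superflows. These start inside $\{u_0\leq\lambda\}$ and $\{u_0\geq\lambda\}$ respectively. By (i) they stay inside $\{u(\cdot,t)\leq\lambda\}$ and $\{u(\cdot,t)\geq\lambda\}$, which gives the statement about compact sets.

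By \eqref{eq:step}, the sets $E^h_t\Delta E$ lie in a bounded set independent of $h$. Dominated convergence gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:stab}
Let $X_n\to X$ in $Z$, and let $u_0:Z\to\R$ be continuous and constant outside a bounded set. Let $u_n$ and $u$ be the level set solutions in $X_n$ and $X$ starting from the restrictions of $u_0$. Then $u_n(x_n,t)\to u(x,t)$ for every $t\geq0$, whenever $X_n\ni x_n\to x$.
\end{theorem}
\begin{proof}
Suppose that $u_n(x_n,t)\leq\lambda$ along a subsequence. By the previous proof, the sets $\{u_n(\cdot,\tau)\leq\lambda\}$ form regular superflows. By Lemma~\ref{lem:comp}, a further subsequence converges to a superflow $(E_\tau)$ in $X$, with $E_0\subset\{u_0\leq\lambda\}$ and $x\in E_t$. Theorem~\ref{thm:main}(i) gives $u(x,t)\leq\lambda$. Hence $u(x,t)\leq\liminf_nu_n(x_n,t)$. The inequality $u(x,t)\geq\limsup_nu_n(x_n,t)$ is obtained from the superlevel sets.
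\end{proof}

\begin{remark}[The smooth case]{\rm
Let $X$ be $\R^n$ or a closed Riemannian manifold with ${\rm Ric}\geq K$. Let $\Gamma_t$, $0\leq t\leq T$, be a smooth compact hypersurface moving by mean curvature. Then $\sfd_{\Gamma_t}$ is Lipschitz in $t$, and the classical Laplacian comparison gives $\partial_t\sfd_{\Gamma_t}\geq\Delta\sfd_{\Gamma_t}+K\sfd_{\Gamma_t}$ in the sense of distributions away from $\Gamma_t$. So $\Gamma_t$, extended by $\emptyset$ for $t>T$, is a superflow. By Theorem~\ref{thm:avoid}, every superflow avoids every smooth flow from which it is initially disjoint.

The sublevel and superlevel sets of the viscosity solution $\tilde u$ are the largest families with this property \cite{Il}. Hence $\{u\leq\lambda\}\subset\{\tilde u\leq\lambda\}$ and $\{u\geq\lambda\}\subset\{\tilde u\geq\lambda\}$ for all $\lambda$, that is, $u=\tilde u$. In any $\CD(K,N)$ space, Theorem~\ref{thm:main}(iii) shows that $u$ does not depend on the choice of $K$ and $N$.\fr}
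\end{remark}

\section{Some open problems}

The constants in Theorems~\ref{thm:lap} and~\ref{thm:avoid} do not depend on $N$. Finite dimensionality is used for compactness, for (P3), and for the speed bound \eqref{eq:step}, which degenerates as $N\to\infty$. It would be interesting to find a substitute for condition (a) under which the flow is well posed in $\CD(K,\infty)$ spaces.

In $\R^n$, almost every level set of a solution with regular initial datum is a Brakke flow. We do not know whether a sharp dissipation inequality for the perimeter holds for almost every level set in an $\RCD(K,N)$ space.

Finally, by Theorem~\ref{thm:lap}, the Minkowski content and the perimeter agree for every nonempty set produced by the scheme \eqref{eq:ATW}. It is natural to ask whether they still agree for the limit flow, for almost every level and almost every time.

\end{document}
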